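\documentclass[12pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\Omega}
\newcommand{\Dc}{\overline{\Omega}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Le}{\mathcal{L}}
\title[Regularity of the Bergman and $\dbar$-Neumann operators]{On regularity
of the Bergman projection and the $\dbar$-Neumann operator on Hartogs domains
in $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For every $n\geq 4$ we construct a smooth bounded pseudoconvex Hartogs domain
in $\C^n$ that satisfies Condition R, although its $\dbar$-Neumann operator on
$(0,1)$-forms is not globally regular.
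\end{abstract}
\maketitle

Let $\D$ be a smooth bounded pseudoconvex domain in $\C^n$. We write $N_q$ for
the $\dbar$-Neumann operator on $L^2_{(0,q)}(\D)$, which exists by
\cite{Hormander}, and $\B_q$ for the orthogonal projection onto the
$\dbar$-closed $(0,q)$-forms. Thus $\B=\B_0$ is the Bergman projection onto
$A^2(\D)$. These operators are related by
\begin{equation}\label{Kohn}
\B_q=\mathbf{I}-\dbar^*N_{q+1}\dbar,\qquad \B_1=\dbar\,\dbar^*N_1 .
\end{equation}
Background can be found in \cite{StraubeBook}.

An operator is called (globally) \emph{regular} if it preserves smoothness up
to the boundary. Regularity is the main reason for studying compactness of
$N_q$, which implies it \cite{KohnNirenberg}. Regularity of $\B$ is
\emph{Condition R} of Bell and Ligocka \cite{BellLigocka}. It implies
regularity of every Hankel operator $H_\psi h=(\mathbf{I}-\B)(\psi h)$,
$h\in A^2(\D)$, with symbol $\psi\in C^\infty(\Dc)$.

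By \eqref{Kohn}, regularity of $N_1$ implies Condition R. This paper concerns
the opposite implication.
\begin{quote}
\textit{If a smooth bounded pseudoconvex domain in $\C^n$ satisfies
Condition R, must its $\dbar$-Neumann operator $N_1$ be regular?}
\end{quote}

Boas and Straube \cite{BoasStraube90} proved that $N_q$ is regular exactly when
$\B_{q-1}$, $\B_q$ and $\B_{q+1}$ all are. In $\C^2$ the last two conditions
are automatic for $q=1$, so the answer there is yes. To our knowledge the
question has remained open in higher dimensions. Property $(P)$ \cite{Catlin84}
and the existence of a plurisubharmonic defining function \cite{BoasStraube91}
give regularity in all degrees at once. On the worm domains of Diederich and
Forn\ae ss \cite{DiederichFornaess}, the irregularity found by Barrett
\cite{Barrett92} and Christ \cite{Christ} is already visible on functions. The
same is true of the higher dimensional examples in \cite{BarrettSahutoglu}.

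\begin{remark}
The parallel problem for compactness is D'Angelo's question, which asks whether
compactness of the Hankel operators on $A^2(\D)$ forces compactness of $N_1$.
Positive answers were given by Fu and Straube \cite{FuStraube} for convex
domains, and by \c{S}ahuto\u{g}lu and Zeytuncu \cite{SahutogluZeytuncu} for
smooth bounded pseudoconvex Hartogs domains in $\C^2$.
\end{remark}

We show that for regularity the answer is no, even among Hartogs domains.

\begin{theorem}\label{Thm1}
For every $n\geq4$ there is a smooth bounded pseudoconvex complete Hartogs
domain $\D\subset\C^n$ with the following properties.
\begin{enumerate}
\item[(a)] $\B:W^{s+\ep}(\D)\to W^s(\D)$ is bounded for all $s\geq0$ and
$\ep>0$. In particular, $\D$ satisfies Condition R.
\item[(b)] There is $g\in C^\infty_{(0,1)}(\Dc)$ such that $\B_1g$ is not
smooth on $\Dc$. In particular, neither $N_1$ nor $N_2$ is regular.
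\end{enumerate}
\end{theorem}

The construction does not decide the case $n=3$.

Here is the idea. Our domain is fibered by thin balls over a worm domain in
$\C^3$. At frequency $e^u$, the radius of the balls acts as a weight on the
complex surface in the boundary of the worm, and this weight can be changed
slowly with $u$. Singularities move toward higher frequencies, and on some
ranges of $u$ we install barriers that damp them. A barrier of order $j$ damps
the Bergman projection at a rate of at least $j^{5/2}$, but damps $\B_1$ at a
rate of at most $j^2$, up to constants. We let such barriers occupy a
proportion of about $j^{-2}$ of the $u$-axis.

The proof of (b) follows the outline of \cite{Barrett92,Christ}: an a priori
estimate beyond a resonance is contradicted in a scaling limit. We obtain that
estimate by the blow-up argument familiar from elliptic equations on
cylindrical ends. That complex discs in the boundary can be neutralized by the
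surrounding geometry was shown, for compactness, by Wang, Yuan and Zhang
\cite{WangYuanZhang}.

We denote Sobolev norms by $\|\cdot\|_s$, the $L^2$ norm by $\|\cdot\|$, and
the complex Hessian of $f$, viewed as a Hermitian form, by $\Le f$. For a
$(0,1)$-form $\alpha\in\mathrm{Dom}(\dbar^*)$ that is smooth on $\Dc$, put
$Q(\alpha)=\|\dbar\alpha\|^2+\|\dbar^*\alpha\|^2$. We use the standard
estimates \cite[Chapter 2]{StraubeBook}
\begin{equation}\label{Basic}
\|\overline\nabla\alpha\|^2\leq Q(\alpha),\qquad
\int_\D\Le\lambda(\alpha)\leq e\,Q(\alpha).
\end{equation}
Here $\overline\nabla$ collects the antiholomorphic derivatives of the
coefficients, and $\lambda\in C^2(\D)$ is plurisubharmonic with
$0\leq\lambda\leq1$. If $\lambda$ is smooth on $\Dc$, this bound is needed only
on the support of $\alpha$.

We first describe a class of domains. For
$z=(z_0,z_1,z_2)\in\C\times(\C^*)^2$ put $x=(x_1,x_2)=(\log|z_1|,\log|z_2|)$.
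Let $\Psi(x)=\Psi_0(|x|^2)$, where $\Psi_0(t)=0$ for $t\leq1$ and
$\Psi_0'(t)=e^{t-1/(t-1)}$ for $t>1$. Set
\[\zeta=1-z_0e^{-ix_1},\qquad \delta=1-|\zeta|^2-\Psi(x),\qquad
W=\{\delta>0\},\qquad u=-\log\delta .\]
Given smooth real functions $\tau(u)$ and $M(u)>0$ on $\R$, define
\begin{gather*}
q_\tau(x)=(1+\tau^2)x_1^2+x_2^2,\qquad J=(1+\tau^2)^{1/4},\qquad
\varphi_0(u)=\int_0^u\frac{du'}{M(u')},\\
\Theta(u,x)=e^{M(q_\tau-1)}+\tau x_2+\frac{|x|^2}{M},\qquad
\Theta^*=\Theta+3\tanh\big(J(q_\tau-1)\big),
\end{gather*}
and let $\varphi=\varphi_0+\Theta$ and $\varphi^*=\varphi_0+\Theta^*$. We call
$(\tau,M)$ \emph{admissible} if the following hold wherever $\Psi(x)\leq2$.
\begin{enumerate}
\item[(i)] For $u\leq0$ we have $\tau=0$ and $M=100$. The function $M$ is
nondecreasing and unbounded, and $100(1+\tau^2)^2\leq M\leq100+u$ for $u\geq0$.
\item[(ii)] $|\tau'|+|M'|+|\Theta_u|+|\Theta_{uu}|+|\nabla_x\Theta_u|
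\leq1/(100M)$, and the same is true with $\Theta^*$ in place of $\Theta$.
\item[(iii)] Each derivative of $\varphi$ is $O(u)$ as $u\to\infty$. Those of
orders $1,2,3$ are bounded by $C_0+u$ for $u\geq0$, where $C_0$ is their bound
for $u\leq0$.
\end{enumerate}
With $r=n-3$, the corresponding \emph{admissible domain} is
\[\D=\{(z,w)\in W\times\C^r:\lambda<1\},\qquad
\lambda=|w|^2e^{2\varphi(u,x)}.\]

The proof of Theorem \ref{Thm1} rests on six lemmas.

\begin{lemma}\label{LemGeometry}
An admissible domain is smooth, bounded and pseudoconvex. It has a defining
function $\rho=\Phi(x,|w|)-\delta$ with $\Phi\geq0$, whose $C^3$ norm is
bounded independently of $(\tau,M)$. Moreover, $1/(2M)\leq\varphi_u\leq2/M$,
and on $W$ we have
\begin{align}
\Le\varphi&\geq\frac cM\Big(|\partial u|^2+|\partial x|^2
+\frac1\delta\Big|dz_0-\frac{iz_0}{2z_1}dz_1\Big|^2\Big)
+Me^{M(q_\tau-1)}|\partial x|^2,\label{Hess1}\\
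\Le\varphi^*&\geq J^5\,\mathbf 1_{\{q_\tau\geq1-1/J\}}|\partial x_1|^2,
\label{Hess2}
\end{align}
where $c>0$ is an absolute constant.
\end{lemma}
\begin{proof}
The bounds on $\varphi_u$ follow from (ii). Let $\theta$ be a local branch of
$\arg z_1$, so that $|\partial\theta|=|\partial x_1|$. Then
\[-e^\theta\delta=-2\,\mathrm{Re}(z_0z_1^{-i})+|z_0z_1^{-i/2}|^2+e^\theta\Psi.\]
Since $\Psi_0''\geq\Psi_0'\geq0$, with $t=|x|^2$ we have
\[e^{-\theta}\Le(e^\theta\Psi)\geq\Psi_0'\big(|\partial t|^2
-2|\partial\theta||\partial t|+2|\partial x|^2\big)\geq0 .\]
Hence $W$ is pseudoconvex, and $u-\theta=-\log(e^\theta\delta)$ satisfies
\[\Le u\geq|\partial(u-\theta)|^2
+\frac1\delta\Big|dz_0-\frac{iz_0}{2z_1}dz_1\Big|^2 .\]
Now $\Le\varphi$ equals $\varphi_u\Le u$ plus the real Hessian of $\varphi$
evaluated on $(\partial u,\partial x)$. The Hessian in $x$ is at least
$2/M+2Me^{M(q_\tau-1)}$. By (ii), the terms containing $\varphi_{uu}$ and
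$\nabla_x\varphi_u$ are at most $3(|\partial u|^2+|\partial x|^2)/(100M)$ in
absolute value. As
$|\partial u|^2\leq2|\partial(u-\theta)|^2+2|\partial x|^2$, we get
\eqref{Hess1}. Thus $\D$ is pseudoconvex, and it is clearly bounded.

The function $q\mapsto e^{M(q-1)}+3\tanh(J(q-1))$ is increasing, is convex by
(i), and has derivative at least $J$ for $q\geq1-1/J$. The same computation
therefore gives \eqref{Hess2}.

For $w\neq0$ let $\Phi=e^{-u}$, where $u$ solves $\varphi(u,x)=-\log|w|$, and
let $\Phi(x,0)=0$. Then $\D=\{\Phi<\delta\}$. By implicit differentiation, (i)
and (iii), a derivative of $\Phi$ of order $l$ is
$O(u^{C_l}e^{-u+l\varphi})$ as $w\to0$. Since $\varphi=o(u)$, the function
$\Phi$ is smooth and flat at $w=0$. For $l\leq3$ the bound is uniform, because
$\varphi\leq C+u/50$ for $u\geq0$. Finally, $d\rho\neq0$ on $b\D$: one uses the
$\zeta$-derivative if $\zeta\neq0$, the $w$-derivative if $w\neq0$, and
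$\nabla\Psi$ at the remaining points, where $\Psi=1$.
\end{proof}

In the smooth coordinates $(\zeta,z_1,z_2,w)$, rotation of $\zeta$ preserves
$\D$ and its volume, although it is not holomorphic. Let $T$ be its generator.
Let $T_1,T_2,T_3$ generate multiplication of $z_1,z_2,w$, respectively, by
$e^{i\theta}$.

\begin{lemma}\label{LemTransverse}
There is $C$ such that, for every admissible $\D$ and $f\in C^\infty(\Dc)$,
\begin{equation}\label{Elliptic}
\|f\|_1\leq C\Big(\|\dbar f\|+\|Tf\|+\sum_i\|T_if\|+\|f\|\Big).
\end{equation}
If $h$ is holomorphic, $s$ is an integer, and $T^lh,T_i^lh\in L^2(\D)$ for
$0\leq l\leq s$, then $h\in W^s(\D)$, with the corresponding estimate.
\end{lemma}
\begin{proof}
In the three cases at the end of the last proof, the field $T$, the field
$T_3$, or one of $T_1,T_2$ is transverse to the complex tangent space. The
transversality is uniform, since $|w|\Phi_{|w|}\geq\Phi$ and $\nabla\Phi$ is
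small where $\Phi$ is. For a complex tangential field $L$ of type $(1,0)$,
integration by parts gives
$\|Lf\|^2\leq C(\|\overline Lf\|^2+\|f\|\|f\|_1)$. This proves
\eqref{Elliptic}. The second assertion is the known fact that Sobolev
regularity of a holomorphic function is locally controlled by powers of any
tangential field transverse to the complex tangent space; see
\cite{Barrett82,Barrett86}.
\end{proof}

Write $f=\sum_{k\in\mathbb Z}f_{(k)}$ with $Tf_{(k)}=ikf_{(k)}$, and call $k$
the \emph{frequency}. We compute $W^1$ norms in the coordinates
$(\zeta,z_1,z_2,w)$, so that this decomposition is orthogonal in $W^1$ as well
as in $L^2$. A sequence $\mu$ acts by $\mu f=\sum\mu_kf_{(k)}$, and on forms it
acts on the Euclidean coefficients. Each Euclidean coordinate derivative $Z$ is
a sum of vector fields that shift frequencies by $0$ or $\pm1$. Likewise
$Z\rho$ contains only the frequencies $0,\pm1$. Hence, with
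$\mu'_k=\max_\pm|\mu_{k\pm1}-\mu_k|$,
\begin{equation}\label{Comm}
\|[Z,\mu]f\|\leq C\|\mu'f\|_1,\qquad
\|[Z\rho,\mu]f\|_s\leq C\|\mu'f\|_s\quad(s=0,1).
\end{equation}

The next three lemmas prepare the proof of (b). Let $\mathcal V(\D)$ consist of
the $(0,1)$-forms in $\ker\dbar^*$ that are smooth on $\Dc$ and invariant under
the flows of $T_1,T_2,T_3$. For $v\in\mathcal V(\D)$ and $j=1,2$, let $v_j$ be
the coefficient of $d\bar z_j/\bar z_j$. On invariant functions,
$2\bar z_j\partial/\partial\bar z_j$ acts as $X_j$, where
\[X_1=\partial_1+i(1-\zeta)\partial_\zeta-i(1-\bar\zeta)\partial_{\bar\zeta},
\qquad X_2=\partial_2,\]
and $\partial_j=\partial/\partial x_j$ with $\zeta$ fixed. For an integer $U$,
let $\Pi_U$ be the projection onto the frequencies $e^U\leq k<e^{U+1}$, and put
\[a(U)=e^{-U}\|\Pi_Uv\|_1 .\]
Then
\begin{equation}\label{Blocks}
c\|\Pi_Uv\|\leq a(U)\leq C(\|v\|+\|\dbar v\|).
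\end{equation}
The first inequality is clear. For the second, apply \eqref{Elliptic} to
$\mu v$ with $\mu_k=(K+|k|)^{-1}$. By \eqref{Comm} the commutator terms are
absorbed when $K$ is a large constant, and \eqref{Basic} bounds the rest.

In Lemmas \ref{LemMass} and \ref{LemLimit} we consider a sequence of admissible
domains $\D$, integers $U$ and forms $v\in\mathcal V(\D)$, with the index
suppressed. We assume that
\begin{equation}\label{Sequence}
\begin{gathered}
M(U)\to\infty,\qquad \tau(U)\to\tau_\infty\in\R,\\
\limsup\big(a(U+l)+\|\Pi_{U+l}\dbar v\|\big)<\infty
\quad\text{for each } l\in\mathbb Z.
\end{gathered}
\end{equation}
Put $q=q_{\tau_\infty}$, $E=\{q<1\}$ and $R=e^{-\varphi_0(U)}$. By (i),
$U\to\infty$ and $RM(U)\leq100$. For real $\chi\in C_0^\infty(\R)$, a
superscript $\chi$ denotes the action of the sequence $\chi(\log k-U)$,
extended by zero to $k\leq0$. For $A\subset\R^2$, we write $\|\cdot\|_A$ for
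the $L^2$ norm over the part of $\D$ where $x\in A$.

Let $\D_x$ be the $(\zeta,w)$-slice of $\D$ over $x$, and let
\[V_k(x)=\int_{\D_x}|\zeta|^{2k}
=c_r\int_0^{1-\Psi}(1-\Psi-\delta)^ke^{-2r\varphi(-\log\delta,x)}\,d\delta .\]
The bounds on $\varphi_u$ and dominated convergence give
\begin{equation}\label{Volumes}
V_k(x)\leq\frac Ck\,e^{-2r\varphi(\log k,x)},\qquad
kR^{-2r}V_k(x)\to c_re^{-2r\tau_\infty x_2}\mathbf 1_E(x).
\end{equation}
The limit is uniform for bounded $\log k-U$ and for $x$ away from $bE$.

For $E'\Subset E$ and $c_0=e^{-3-|\tau_\infty|}$, the product set
\[\D'=\{x\in E',\ |\zeta|^2<1-e^{-U},\ |w|<c_0R\}\]
is eventually contained in $\D$. On $\D'$, average $v_j$ in $w$ and then apply
the Bergman projection of the $\zeta$-disc. Call the result
$b_j=\sum b_{j,k}(x)\zeta^k$.

\begin{lemma}\label{LemMass}
Assume \eqref{Sequence} and fix $\chi$.
\begin{enumerate}
\item[(a)] $\|\overline\nabla v^\chi\|$ is bounded.
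\item[(b)] For $E'\Subset E$ and $i,j\in\{1,2\}$, we have
$\|v_j^\chi-b_j^\chi\|_{E'}\to0$, and $\|X_ib_j^\chi\|_{E'}$ is bounded.
\item[(c)] If $\|v_1^\chi\|_{E'}+\|v_2^\chi\|_{E'}\to0$ for every
$E'\Subset E$, then $\|v^\chi\|\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\|v^\chi\|+e^{-U}\|v^\chi\|_1\leq C$. By \eqref{Comm}, applying
$\dbar$ or its formal adjoint to $v^\chi$ gives bounded sequences. On $b\D$ the
normal component of $v^\chi$ is a sum of commutators of the second kind in
\eqref{Comm}. Subtracting a multiple of $\dbar\rho$, we obtain smooth forms
$\alpha\in\mathrm{Dom}(\dbar^*)$ with
\[\|\alpha-v^\chi\|\leq Ce^{-U},\qquad\|\alpha-v^\chi\|_1\leq C,
\qquad Q(\alpha)\leq C.\]
Thus (a) follows from \eqref{Basic}.

Next we locate the mass of a coefficient $f$ of $v^\chi$. Let $P_\zeta$ and
$P_w$ be the Bergman projections on the $\zeta$-discs and on the $w$-balls of
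$\D$. On each disc $f-P_\zeta f=\partial_\zeta G$, where $G$ vanishes on the
boundary and has frequencies comparable to $e^U$. Hence
\begin{equation}\label{Disc}
e^U\|f-P_\zeta f\|+\|\nabla_\zeta(f-P_\zeta f)\|
\leq C\|\partial_{\bar\zeta}f\| .
\end{equation}
Since $-\rho$ is the square of the radius of the disc minus $|\zeta|^2$,
integrating the monomials $\zeta^k$ shows that
\begin{equation}\label{Depth}
\int_{\{-\rho\geq ye^{-U}\}}|f|^2\leq Ce^{-cy}+o(1),
\quad\text{uniformly in } y>0.
\end{equation}

The function $f$ has degree $0$ or $1$ under $w\mapsto e^{i\theta}w$. The
analogue of \eqref{Elliptic} on the $w$-balls, rescaled to unit radius,
therefore shows that the mass of $f$ on $\{\lambda\geq1-\ep\}$ is $O(\ep)$. On
$\{\lambda\leq1-\ep\}$ we have $-\rho\geq\ep\delta/4$, because
$\varphi_u\leq1$. By \eqref{Depth}, the mass of $f$ on $\{u\leq U/2\}$ tends to
zero. The radii of the balls with $u\geq U/2$ tend to zero uniformly, so
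H\"ormander's estimate on these balls gives
\begin{equation}\label{Ball}
\|f-P_wf\|\to0 .
\end{equation}

Now $P_wf$ is homogeneous of degree $0$ or $1$ in $w$. On every ball it has a
fixed proportion of its mass in $\{\lambda\leq1/4\}$, and a fixed proportion in
$\{\lambda\geq1/4\}$. The first fact and \eqref{Depth} show that the mass of $f$
on $\{u\leq U-l\}$ is at most $Ce^{-ce^l}+o(1)$. Its mass on $\{u\geq U+l\}$ is
at most $Ce^{-U-l}\|f\|\|f\|_1\leq Ce^{-l}$, by the trace inequality. Let
$G_l=\{|u-U|\leq l,\ \lambda\geq1/4\}$. The second fact now gives, for every
$A\subset\R^2$,
\begin{equation}\label{Layer}
\|\alpha\|_A^2\leq C\int_{G_l\cap\{x\in A\}}|\alpha|^2+Ce^{-l}+o(1).
\end{equation}

To prove (c), observe that
$\Le\lambda=e^{2\varphi}|dw+2w\,\partial\varphi|^2+2\lambda\Le\varphi$. On $G_l$
we have $M\delta\to0$, $e^{-\varphi}\to0$, and eventually
$e^{-\varphi}|\nabla_x\varphi|\leq C$, with $C$ independent of $l$. Therefore
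\eqref{Hess1} yields
\begin{equation}\label{Pointwise}
|\alpha|^2\leq C(|\alpha_1|^2+|\alpha_2|^2)+o(1)\,\Le\lambda(\alpha)
\quad\text{on } G_l.
\end{equation}
Where $q\geq1+\ep$, the last term of \eqref{Hess1} allows us to omit
$C(|\alpha_1|^2+|\alpha_2|^2)$. By \eqref{Basic} and \eqref{Layer},
$\|\alpha\|_{\{q\geq1+\ep\}}\to0$ for each $\ep>0$.

Let $\beta(x)$ be a cutoff equal to $1$ on $\{q\leq1+\ep\}$ and supported in
$\{q\leq1+2\ep\}$. Then $\limsup Q(\beta\alpha)\leq C$, independently of $\ep$.
Applying \eqref{Basic} to $\beta\alpha$ and the function $e^{(q-1)/\ep-2}$, we
find that $\alpha_1$ and $\alpha_2$ have mass at most $C\ep+o(1)$ over
$\{|q-1|\leq\ep\}$. Under the hypothesis of (c), they consequently tend to zero
in $L^2(\D)$. Then \eqref{Layer} and \eqref{Pointwise} give (c).

For (b), let $f=v_j^\chi-b_j^\chi$. By \eqref{Volumes}, $\|f\|_{E'}$ is
bounded. Also $f\to0$ in $L^2(\D')$, by \eqref{Disc} and H\"ormander's estimate
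on the factors of $\D'$. Fix a small constant $\ep_0>0$. By \eqref{Ball}, it
suffices to show that $f\to0$ on $\{x\in E',\lambda\leq\ep_0\}$. On the part of
this set where $|w|\geq c_0R$, we have $\varphi(u,x)\leq\varphi(U,x)-1$. There
$U-u\to\infty$, and \eqref{Depth}, which is valid for this $f$ as well, applies.
Where $|w|<c_0R$, the function $P_\zeta f$ has at least a fixed proportion of
its mass in $\D'$. Thus $\|f\|_{E'}\to0$.

Finally, let $\tilde f$ be the average of $f$ in $w$ on $\D'$. It is orthogonal
to the holomorphic functions on each $\zeta$-disc of $\D'$. So are
$\partial_1\tilde f$ and $X_2\tilde f$, while
\begin{equation}\label{Error}
|X_1\tilde f-\partial_1\tilde f|\leq C|1-\zeta||\nabla_\zeta\tilde f|,
\qquad\|\nabla_\zeta\tilde f\|_{L^2(\D')}\leq C
\end{equation}
by \eqref{Disc}. The functions $X_ib_j^\chi$ are holomorphic in $\zeta$. Hence
(a) and \eqref{Error} bound them on $\D'$, and \eqref{Volumes} bounds them over
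$E'$.
\end{proof}

For real $\tau$, consider on the ellipse $\{q_\tau<1\}$ the operator
\[\mathcal A_\tau=-\partial_1^2
+e^{2x_1-2x_2}\big(-\partial_2^2+(r\tau-1)^2\big)\]
with Dirichlet boundary conditions. It is positive and self-adjoint in
$L^2(e^{2x_2}dx)$, and it has compact resolvent.

\begin{lemma}\label{LemLimit}
Assume \eqref{Sequence}. Suppose that $H\in C_0^\infty(\R\times E)$ and that,
for each $l$,
\[\Big\|\Pi_{U+l}\Big(X_1v_2-X_2v_1
-R^{-r}\sum_{k\geq1}H(\log k-U,x)\zeta^k\Big)\Big\|\to0 .\]
After passing to a subsequence, there is $F(t,x)\in W^1_{loc}(\R^3)$, vanishing
outside $\R\times\overline E$, such that:
\begin{enumerate}
\item[(a)] $\|F\|_{L^2([l,l+1]\times E)}\leq C\limsup a(U+l)$, with $C$
independent of $l$;
\item[(b)] $F_{tt}-\mathcal A_{\tau_\infty}F
=-c_re^{it+(1+i)x_1-(r\tau_\infty+1)x_2}H$ on $\R\times E$;
\item[(c)] if $F=0$, then $a(U)\to0$.
\end{enumerate}
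\end{lemma}
\begin{proof}
For $k\geq0$ let $c_{j,k}(x)=\int_{\D_x}v_j\bar\zeta^k$. These functions have
compact support in $\R^2$. Note that
\begin{equation}\label{X1}
X_1\sum f_k\zeta^k=\sum\big(\partial_1f_k+i(k+1)f_{k+1}-ikf_k\big)\zeta^k .
\end{equation}
For the pairing $\sum_k\int\gamma_k\bar f_k\,dx$, the adjoint of this operator
is $-Y$, where
\[(Y\gamma)_k=\partial_1\gamma_k-ik(\gamma_k-\gamma_{k-1}).\]
Since $v$ is orthogonal to $\dbar(f(x)\zeta^k)$ for every smooth $f$, we have
$e^{2x_2}Yc_1+e^{2x_1}\partial_2c_2=0$ as distributions on $\R^2$. Put
$\gamma_k=\int_{-\infty}^{x_2}e^{2y}c_{1,k}(x_1,y)\,dy$. Then
\begin{equation}\label{Potential}
\partial_2\gamma=e^{2x_2}c_1,\qquad Y\gamma=-e^{2x_1}c_2 .
\end{equation}
For large $x_2$ we have $Y\gamma=0$, and each $\gamma_k$ has compact support in
$x_1$. Induction on $k$ shows that $\gamma_k=0$ there. Thus the $\gamma_k$ are
supported in a fixed compact set.

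Regard $e^UR^{-r}\gamma_k$ and $e^UR^{-r}c_{j,k}$ as step functions of
$t=\log k-U$. They are bounded in $L^2_{loc}$, by Bessel's inequality and
\eqref{Volumes}. Pass to weak limits $\Gamma$ and $C_j$. By \eqref{Volumes},
$C_j$ vanishes outside $\R\times\overline E$, and $e^tC_j$ satisfies the bound
in (a). From \eqref{Potential} we get
\begin{equation}\label{PotentialLimit}
\partial_2\Gamma=e^{2x_2}C_1,\qquad
(\partial_1-i\partial_t)\Gamma=-e^{2x_1}C_2 .
\end{equation}
This system is elliptic, so $\Gamma\in W^1_{loc}$. As $E$ is convex, $\Gamma$
vanishes outside $\R\times\overline E$. Define $F$ by
\[\Gamma=e^{(1-i)(x_1-it)+(1-r\tau_\infty)x_2}F .\]
Then $|F|$ is comparable to $e^t|\Gamma|$, and integration in $x_2$ gives (a).

By Lemma \ref{LemMass}(b) and \eqref{Volumes}, the step functions $R^rb_{j,k}$
converge weakly, locally in $\R\times E$, to
$B_j=c_r^{-1}e^{t+2r\tau_\infty x_2}C_j$. Pair the hypothesis of the lemma, on
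$\D'$, with
\[p=R^{-r}\sum\eta(\log k-U,x)\zeta^k,\qquad\eta\in C_0^\infty(\R\times E').\]
We may replace $v$ by $v^\chi$, where $\chi=1$ near the $t$-support of $\eta$.
Since $\|(1-\zeta)p\|\to0$, \eqref{Error} allows us to replace $v_j^\chi$ by
$b_j^\chi$. Using \eqref{X1} and summation by parts, we obtain
\[(\partial_1+i\partial_t+i)B_2-\partial_2B_1=H .\]
Substitution of \eqref{PotentialLimit} and of the definition of $F$ gives (b).

For (c), we first show that the convergence to $\Gamma$ is strong in
$L^2_{loc}$. Consider a sequence $\gamma$ with finite support in $k\geq1$ and
compact support in $x$. Summing the identity
\[|k\gamma_k-(k-1)\gamma_{k-1}|^2
=k(k-1)|\gamma_k-\gamma_{k-1}|^2+k|\gamma_k|^2-(k-1)|\gamma_{k-1}|^2,\]
we find, in $\ell^2(L^2(\R^2))$, that
\[\|Y\gamma\|^2-\|Y^*\gamma\|^2=\sum k\|\gamma_k-\gamma_{k-1}\|^2 .\]
Also $((Y+Y^*)\gamma)_k=-i((k+1)\gamma_{k+1}-k\gamma_{k-1})$. Consequently
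\[\sum k^2\|\gamma_{k+1}-\gamma_{k-1}\|^2+\sum k\|\gamma_k-\gamma_{k-1}\|^2
\leq C(\|Y\gamma\|^2+\|\gamma\|^2).\]
Apply this to $\chi(\log k-U)\gamma_k$, with $\gamma$ as in \eqref{Potential}.
It follows that translation in $t$ by $\ep$ changes the normalized step
functions by $O(\ep)+o(1)$ in $L^2_{loc}$. Their integrals against any test
function of $t$ are bounded in $W^1(\R^2)$, by \eqref{Potential} and summation
by parts. Rellich's theorem now gives strong convergence.

For $0\leq\beta\in C_0^\infty(E)$, equation \eqref{Potential} implies
\[\int\beta\int_{\D_x}\big(e^{2x_2}v_1^\chi\overline{b_1^\chi}
+e^{2x_1}v_2^\chi\overline{b_2^\chi}\big)\,dx=\sum_k\int\gamma_k\bar f_k\,dx,\]
where $\sum f_k\zeta^k=X_1(\beta b_2^{\chi^2})-X_2(\beta b_1^{\chi^2})$. The
last function is bounded in $L^2(\D)$ by Lemma \ref{LemMass}(b). If $F=0$, the
right side tends to zero, by strong convergence and \eqref{Volumes}. Parts (b)
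and (c) of Lemma \ref{LemMass} then give $\|v^\chi\|\to0$. Choosing $\chi=1$ on
$[0,1]$ and using \eqref{Elliptic}, we conclude that
\[a(U)\leq e^{-U}\|v^\chi\|_1
\leq C\big(e^{-U}\|\overline\nabla v^\chi\|+\|v^\chi\|\big)\to0.\qedhere\]
\end{proof}

Let $0<\nu_1<\nu_2\leq\cdots$ be the square roots of the eigenvalues of
$\mathcal A_\tau$; the first eigenvalue is simple. Put
$\sigma(\tau)=(\nu_1+\nu_2)/2$. Rescaling the ellipse to a disc and using the
min-max principle, we see that $\sigma$ is continuous and that
\begin{equation}\label{Rate}
\sigma(\tau)\leq C(1+|\tau|).
\end{equation}
For an admissible pair define $S(u)=\int_0^u\sigma(\tau(u'))\,du'$.

\begin{lemma}\label{LemMaximum}
For each $j\geq1$ there is a number $A_j$ with the following property. Let $\D$
be admissible and $v\in\mathcal V(\D)$. Suppose that $e^Sa$ attains its maximum
over the nonnegative integers at $U$, and that $|\tau(U)|\leq j^2$ and
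$M(U)\geq A_j$. Then
\[a(U)\leq A_j\max_{|l|\leq A_j}\|\Pi_{U+l}\dbar v\| .\]
\end{lemma}
\begin{proof}
Otherwise, take counterexamples with $A_j$ replaced by $1,2,3,\dots$, and
normalize them by $a(U)=1$. A subsequence satisfies \eqref{Sequence} and the
hypothesis of Lemma \ref{LemLimit} with $H=0$. By maximality and (ii),
$\limsup a(U+l)\leq e^{-\sigma(\tau_\infty)l}$ for all $l\in\mathbb Z$.

The coefficient of $F$ along the $i$th eigenfunction of
$\mathcal A_{\tau_\infty}$ is a combination of $e^{\nu_it}$ and $e^{-\nu_it}$.
It is also $O(e^{-\sigma(\tau_\infty)t})$ on the whole line. Since
$\nu_1<\sigma<\nu_2$, it vanishes. Thus $F=0$, which contradicts
Lemma \ref{LemLimit}(c).
\end{proof}

We now choose the domain. Fix $b\in C_0^\infty((2,9))$ with $|b|\leq1$, $b=1$
on $[3,4]$ and $b=-1$ on $[7,8]$. Let $M_0=100$, and choose an increasing
sequence $M_j\geq\max\{A_j,100(1+j^4)^2\}$. We shall select integers
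$L_j\geq M_j+3$ and $0<U_1<U_2<\cdots$. For $u\leq U_1$ put $\tau=0$ and
$M=100$.

The interval $[U_j,U_{j+1}]$, called \emph{stage} $j$, consists of finitely
many periods of length $10j^2L_j$. On a period starting at $u_0$ we set
\[\tau(u)=j^2\,b\big((u-u_0)/L_j\big).\]
On $[U_j,U_j+L_j]$ the function $M$ rises from $M_{j-1}$ to $M_j$ along a
rescaled fixed smooth step. It equals $M_j$ on the rest of the stage.

First take $L_j$ so large that (ii) holds in stage $j$. Then take $U_j$ larger
than $10j^3L_j$ and larger than the bounds, in stage $j$, for the derivatives
of $\varphi$ of orders $1,\dots,j+2$. For $j\geq2$ this is done by putting
enough periods into stage $j-1$. The resulting pair is admissible, and from now
on $\D$ is its domain. In each period $\tau$ vanishes outside an interval of
length $7L_j$. Hence \eqref{Rate} gives
\begin{equation}\label{Linear}
S(u)\leq Cu\qquad(u\geq0).
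\end{equation}

For $m=(m_1,m_2,m')\in\mathbb Z^2\times\mathbb Z_{\geq0}^r$, let $L^2_m$ be the
space of functions in $L^2(\D)$ that transform like $z_1^{m_1}z_2^{m_2}w^{m'}$
under separate rotations of $z_1,z_2,w_1,\dots,w_r$. Then $A^2(\D)$ is the
orthogonal sum of the spaces $A^2_m=A^2(\D)\cap L^2_m$. Put $p=2|m'|+2r$ and
\[\kappa=1+\frac pM+M\,\mathbf 1_{\{q_\tau\geq1\}}
+J^5\,\mathbf 1_{\{q_\tau\geq1-1/J\}} .\]

The square of the norm of $w^{m'}f(z)$ is a constant times
$\int_W|f|^2e^{-p\varphi}$. The weight $(p-1)\varphi+\varphi^*+|z|^2$ differs
from $p\varphi$ by a bounded function. By Lemma \ref{LemGeometry}, its complex
Hessian is at least $c\kappa|dz_1|^2$. H\"ormander's theorem, in the form that
measures the data by the inverse of the Hessian of the weight
\cite{Hormander,Demailly}, therefore gives
\begin{equation}\label{Hormander}
\mathrm{dist}(f,A^2_m)^2\leq C\int_\D\kappa^{-1}|\partial f/\partial\bar z_1|^2
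\end{equation}
for all $f\in L^2_m\cap C^\infty(\Dc)$ that are holomorphic in $z_0,z_2,w$.
Here $C$ does not depend on $m$.

Each period of stage $j$ contains the intervals $u_0+[3,4]L_j$ and
$u_0+[7,8]L_j$, on which $\tau=j^2$ and $\tau=-j^2$, respectively. We call the
first an \emph{$m$-barrier} if $m_2<0$, and the second an $m$-barrier if
$m_2\geq0$. On an $m$-barrier, $|2m_2+2-p\tau|\geq pj^2$.

\begin{lemma}\label{LemBarrier}
Let $h\in A^2_m\cap C^\infty(\Dc)$. If $\log k$ is within distance $1$ of the
middle third of an $m$-barrier in stage $j$, then
\[\int_\D\kappa^{-1}|\partial_\zeta h_{(k)}|^2
\leq Cj^{-5}\|\partial_\zeta h_{(k)}\|^2,\]
with $C$ independent of $h,m,j,k$.
\end{lemma}
\begin{proof}
For fixed $z_1$, the function $h_{(k)}$ is a multiple of
$\zeta^kz_2^{m_2}w^{m'}$. So we must bound the mean of $\kappa^{-1}$ for the
probability measure proportional to
\[(1-\Psi-\delta)^{k-1}e^{(2m_2+2)x_2-p\varphi(u,x)}\,d\delta\,dx_2 .\]
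As $\kappa\geq1$, it suffices to show that $\kappa\geq j^5$ outside a set of
probability $O(j^{-5})$.

Write $\delta=(1-\Psi)y$. Given $x$, the density of $y\in(0,1)$ is proportional
to $(1-y)^{k-1}e^{-p\varphi}$, and the derivative of $-p\varphi$ with respect
to $\log y$ lies in $[0,p]$. Thus $y$ lies stochastically between the beta
distributions with parameters $(1,k)$ and $(p+1,k)$. It follows that
\begin{equation}\label{Tails}
\mathbb P(ky\leq e^{-L_j/4})\leq e^{-L_j/4},\qquad
\mathbb P(ky\geq e^{L_j/4})\leq(p+1)e^{-L_j/4}.
\end{equation}
Note also that $\Psi(x)>0$ implies $q_\tau(x)\geq1$.

Suppose that $p\geq M_j^2$. If $\Psi>0$, then $\kappa\geq p/M+M\geq M_j$. If
$\Psi=0$, then outside the first event in \eqref{Tails} we have
$M(u)\leq M_j$, and again $\kappa\geq M_j\geq j^5$.

Suppose that $p<M_j^2$. Then we may discard both events in \eqref{Tails}. If
$\Psi>0$, we get $\kappa\geq M(u)\geq M_j$. If $\Psi=0$, then $u$ lies in the
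barrier, and $\kappa\geq J^5\geq j^5$ unless $q_\tau<1-1/J$.

To estimate the last event, condition on a value of $u$ in the barrier. On the
interval $\{x_2:q_\tau\leq1-1/(2J)\}$, the logarithmic derivative of the
density of $x_2$ is
\[2m_2+2-p\tau-2px_2\big(Me^{M(q_\tau-1)}+1/M\big).\]
By (i), this has constant sign and absolute value at least $j^2$. The interval
extends at least $1/(4J)$ beyond each end of $\{x_2:q_\tau<1-1/J\}$. Hence the
conditional probability of the latter set is at most $(e^{j^2/(4J)}-1)^{-1}$.
This is $O(j^{-5})$, because $J\leq2j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
We begin with (a). Fix $s>0$ and $m$. Let $\omega(u)=30j^2$ on the middle third
of each $m$-barrier in stage $j$, and let $\omega=0$ elsewhere. The mean of
$\omega$ over each period is $1$, and the periods have length $o(u)$. Hence
\begin{equation}\label{Mean}
\int_0^u\omega=u+o(u),\quad\text{uniformly in } m.
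\end{equation}
Let $K=K_0+|m|$, where the large integer $K_0$ will depend only on $s$, and let
$K'>K$. For $k\in\mathbb Z$, let $k^*$ be the point of $[K,K']$ nearest to $k$.
Put
\[\mu_k=\exp\Big(s\int_{\log K}^{\log k^*}\omega\Big).\]
We claim that
\begin{equation}\label{Gap}
\mathrm{dist}(\mu^th,A^2_m)\leq\tfrac14\|\mu^th\|
\qquad(h\in A^2_m,\ -1\leq t\leq1).
\end{equation}

Holomorphic functions smooth on $\Dc$ are dense in $A^2(\D)$ \cite{Catlin80},
and $\mu^t$ is bounded. So we may assume that $h$ is smooth on $\Dc$. If
$\mu_k\neq\mu_{k-1}$, then $k>K$ and Lemma \ref{LemBarrier} applies with some
$j=j(k)\leq\log k$. In that case $|\mu^t_k-\mu^t_{k-1}|\leq Csj^2\mu_k^t/k$.

In particular, the sequence $\eta_k=\mu^t_k/(K+|k|)$ satisfies
$\sup_k\eta'_k/\eta_k\to0$ as $K_0\to\infty$, uniformly in $m,t,K'$. Thus
\eqref{Elliptic} and \eqref{Comm} give $\|\eta h\|_1\leq C\|\mu^th\|$ for large
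$K_0$. The function $\mu^th$ is holomorphic in $z_0,z_2,w$, and
\[2\bar z_1\frac{\partial(\mu^th)}{\partial\bar z_1}
=i\sum_k(\mu^t_k-\mu^t_{k-1})\,\partial_\zeta h_{(k)} .\]
Since $\kappa$ is invariant under rotation of $\zeta$, the terms of this sum
are orthogonal in $L^2(\kappa^{-1})$. By \eqref{Hormander} and
Lemma \ref{LemBarrier},
\[\mathrm{dist}(\mu^th,A^2_m)^2
\leq Cs^2\sum_{\mu_k\neq\mu_{k-1}}\frac{j(k)^4}{j(k)^5}\,
\eta_k^2\|\partial_\zeta h_{(k)}\|^2\leq\frac{Cs^2}{j_0}\|\mu^th\|^2,\]
where $j_0$ is the stage containing $\log K_0$. Taking $K_0$ large proves
\eqref{Gap}.

Let $P_t$ be the orthogonal projection of $L^2_m$ onto $\mu^tA^2_m$. It is norm
continuous in $t$, because $\log\mu$ is bounded. Whenever $\|P_t-P_0\|<1$, this
norm equals $\|(\mathbf I-P_0)P_t\|$ \cite[Theorem I.6.34]{Kato}, which is at
most $1/4$ by \eqref{Gap}. By continuity, $\|P_t-P_0\|\leq1/4$ for all
$t\in[-1,1]$.

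Let $g\in L^2_m$ and $h=\B g$. Then $\mu(h-g)$ is orthogonal to
$\mu^{-1}A^2_m$, so
\[\mu h=(P_1-P_{-1})\mu h+P_{-1}\mu g .\]
Hence $\|\mu h\|\leq2\|\mu g\|$. Letting $K'\to\infty$ and using \eqref{Mean},
we get, for $0<\ep<s$,
\[\|(1+|m|+|k|)^{s-\ep}\B g\|\leq C_{s,\ep}\|(1+|m|+|k|)^{s+\ep}g\|,\]
with a constant independent of $m$. For general $g$ we apply this to its
components in the spaces $L^2_m$ and sum the squares. The resulting right side
is bounded by $C\|g\|_{s+\ep}$, since all the rotations act smoothly on $\Dc$.
When $s-\ep$ is an integer, the left side controls $\|\B g\|_{s-\ep}$, by
Lemma \ref{LemTransverse}. Interpolation completes the proof of (a).

We turn to (b). Suppose that $\B_1$ is regular. Let $e_1>0$ be the first
eigenfunction of $\mathcal A_0$ on the unit disc $E$, with eigenvalue
$\nu_1^2$. Choose $\chi\in C_0^\infty((0,1))$ and $\beta\in C_0^\infty(E)$ such
that
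\begin{equation}\label{Source}
\int e^{(\nu_1+i)t}\chi(t)\,dt\neq0,\qquad
\int_Ee^{(1+i)x_1+x_2}e_1\,\partial_2\beta\,dx\neq0 .
\end{equation}
The second choice is possible because $e^{x_2}e_1$ vanishes on $bE$ and so is
not independent of $x_2$. For $N=1,2,\dots$ put $R_N=e^{-\varphi_0(U_N)}$ and
\[g_N=R_N^{-r}\beta(x)\sum_k\chi(\log k-U_N)\,\zeta^k\,
\frac{d\bar z_1}{\bar z_1},\qquad v^{(N)}=g_N-\B_1g_N .\]
The form $g_N$ is smooth on $\Dc$, so our assumption gives
$v^{(N)}\in\mathcal V(\D)$. Let $a_N$ be the corresponding function $a$. The
form $\dbar v^{(N)}=\dbar g_N$ has all its frequencies in the range of
$\Pi_{U_N}$. By \eqref{Volumes}, $\|g_N\|+\|\dbar g_N\|\leq C$. Hence
$a_N\leq C$, by \eqref{Blocks}.

We claim that
\begin{equation}\label{Decay}
e^{S(U)}a_N(U)\leq Ce^{S(U_N)}\quad\text{for all } U\geq0 \text{ and all } N.
\end{equation}
Since $v^{(N)}$ is smooth, $a_N$ decays faster than every exponential. By
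\eqref{Linear}, the left side of \eqref{Decay} attains its maximum at some $U$.
If $U<U_2$, the claim is clear. If $U\geq U_2$ and $\tau(U)=0$, then
Lemma \ref{LemMaximum} with $j=1$ shows that $a_N(U)=0$ or $|U-U_N|\leq A_1$.
In both cases the claim follows. If $\tau(U)\neq0$ and $U$ lies in stage $j$,
then $M(U)=M_j\geq A_j$ and $|U-U_N|\geq L_j>A_j$. Now Lemma \ref{LemMaximum}
gives $a_N(U)=0$. This proves \eqref{Decay}.

Apply Lemma \ref{LemLimit} to the forms $v^{(N)}$ and the integers $U_N$. Here
$\tau_\infty=0$ and $H=-\chi(t)\partial_2\beta(x)$. By \eqref{Decay} and the
bound $a_N\leq C$, the limit satisfies
\[\|F\|_{L^2([l,l+1]\times E)}\leq C\min\{1,e^{-\sigma(0)l}\}.\]
The function $y(t)=\int_EF(t,x)e_1(x)e^{2x_2}dx$ solves
\[y''-\nu_1^2y=c\,e^{it}\chi(t),\]
where $c\neq0$ by \eqref{Source}. Since $\sigma(0)>\nu_1$, the bound on $F$
forces $y=0$ for $t\geq1$. It also forces $y$ to be a multiple of $e^{\nu_1t}$
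for $t\leq0$. Multiplying the equation by $e^{\nu_1t}$ and integrating by parts
gives $\int e^{(\nu_1+i)t}\chi(t)\,dt=0$, contrary to \eqref{Source}.

Therefore $\B_1$ is not regular. By \eqref{Kohn}, neither $N_1$ nor $N_2$ is
regular.
\end{proof}

\end{document}
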